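# Which energies can a local defect bind? An exact Fermi-surface criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shipman constructed special coupled periodic graph operators in which a local defect creates an embedded eigenvalue with an eigenfunction of unbounded support. We determine exactly when this is possible. Apart from flat bands, it is possible if and only if some irreducible component of the Fermi variety meets the real torus in codimension at least two. Exponential decay is possible if and only if some component misses the torus. For real discrete operators an on-site potential suffices, provided the component is not a cylinder, and this proviso cannot be dropped. On quantum graphs no proviso is needed, and one smooth potential binds any finite set of admissible energies. We also prove the corresponding criterion for periodic Schrödinger operators on $\mathbb R^2$.

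## 1. Setting and results

Let $A$ be a self-adjoint, periodic, finite-range operator on $\ell^2(\mathbb Z^d\times\{1,\dots,\nu\})$. Its *edges* are the pairs $x\ne y$ with $A(x,y)\ne0$. Under $\hat u(z)=\sum_n u(n)z^n$, it becomes a matrix $A(z)$ over $\mathcal R=\mathbb C[z_1^{\pm1},\dots,z_d^{\pm1}]$. For real $\lambda$, the Fermi variety is
$$\Phi_\lambda=\{z\in(\mathbb C^*)^d:\det(A(z)-\lambda)=0\}.$$

A *defect* is a Hermitian matrix $V$ with finitely many nonzero entries. A *potential* is a diagonal defect. We say that $V$ **binds** $\lambda$ if $A+V$ has an $\ell^2$ eigenfunction of unbounded support with eigenvalue $\lambda$. It **binds $\lambda$ exponentially** if this eigenfunction can be chosen exponentially decaying. The eigenvalue is embedded when $\lambda$ lies in the continuous spectrum of $A$.

Call $\lambda$ *flat* if $\Phi_\lambda=(\mathbb C^*)^d$. Then $A$ has a finitely supported eigenfunction, and a weighted sum of disjoint translates shows that $V=0$ binds $\lambda$ exponentially. We exclude this trivial case.

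Let $Z(p)\subset(\mathbb C^*)^d$ be the zero set of an irreducible $p\in\mathcal R$, and let $\mathbb T^d$ be the unit torus. We call $p$ and $Z(p)$

- **atoral** if $\dim_{\mathbb R}(Z(p)\cap\mathbb T^d)\le d-2$, with $\dim\emptyset=-1$ (the term is from [1, 14]);
- **evanescent** if $Z(p)\cap\mathbb T^d=\emptyset$;
- a **cylinder** if the exponents of $p$ lie in an affine hyperplane.

### Previous results

Kuchment and Vainberg [13] showed that no defect binds an energy inside a band if $\Phi_\lambda$ is irreducible. Irreducibility is now known for large classes of discrete operators, notably by Liu [15] and Fillman–Liu–Matos [4].

Shipman [19] constructed coupled discrete and quantum graphs in which a defect binds an embedded energy, using invariant subspaces. He raised the question whether an evanescent component always suffices. Kuchment and Vainberg had conjectured this for Schrödinger operators [12, §5]. Further reducible families appear in [20, 6].

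Massatt, Shipman, Vekhter and Wilson [18] gave a recipe that needs no symmetry; see also [21, §4.3.10]. One chooses a source $f$ that cancels the radiating factor of the determinant, solves $(A-\lambda)u=f$, and looks for $V$ with $Vu=-f$. For a potential, the last step requires $u\neq0$ on $\operatorname{supp}f$. In [18] this step is carried out explicitly for bilayer graphene.

For $-\Delta+q$ on $\mathbb R^2$, absence of impurity eigenvalues inside bands was proved in [12] for separable $q$, and conditionally for general $q$. The survey [11] lists the general problem as open. Liu's recent irreducibility theorem [16] concerns the Bloch variety, rather than its fixed-energy sections.

### New results

**Theorem 1 (all discrete operators).** *Let $\lambda$ be non-flat.*

*(a) Some defect binds $\lambda$ if and only if $\Phi_\lambda$ has an atoral component. In that case, decay $O(|n|^{-N})$ can be achieved for any given $N$.*

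*(b) Some defect binds $\lambda$ exponentially if and only if $\Phi_\lambda$ has an evanescent component. An eigenfunction at $\lambda$ that decays faster than every power decays exponentially.*

*In both parts the defect can be chosen to change only diagonal entries and weights of existing edges.*

**Theorem 2 (potentials).** *Let $A$ have real entries and let $\lambda$ be non-flat. If $\Phi_\lambda$ has an atoral component that is not a cylinder, then a real finitely supported potential binds $\lambda$. If this component is evanescent, the binding can be made exponential.*

*Cylinders must be excluded. There is a real $A$ on $\mathbb Z^2$ and an energy inside its band, with an evanescent component, that is not an eigenvalue for any finitely supported potential.*

For example, the nearest-neighbour operator on single-layer graphene has
$$\Phi_0=Z(1+z_1+z_2)\cup Z(1+z_1^{-1}+z_2^{-1}).$$
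Each component has two points on $\mathbb T^2$. So a potential binds the Dirac energy, but no defect binds it exponentially.

Next let $\Gamma$ be a connected metric graph with a free $\mathbb Z^d$-action and finitely many edge orbits. Let $A=-d^2/dx^2+q$, with $q$ real, bounded and periodic. At each vertex $x$, impose continuity and $\sum_eu_e'(x)=\alpha_xu(x)$, with outgoing derivatives and real periodic $\alpha_x$. Now $\Phi_\lambda$ is the set of $z$ for which $Au=\lambda u$ has a nonzero solution with $u(\cdot+n)=z^{-n}u$.

**Theorem 3 (quantum graphs).** *Let $\lambda_1,\dots,\lambda_r$ be distinct non-flat real energies. There is a real, smooth, compactly supported potential, vanishing near the vertices, that binds all of them if and only if every $\Phi_{\lambda_j}$ has an atoral component. The same holds for exponential binding and evanescent components.*

Finally, let $q\in L^\infty(\mathbb R^2)$ be real and periodic with respect to a lattice. Define $\Phi_\lambda\subset(\mathbb C^*)^2$ by Floquet multipliers in the same way.

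**Theorem 4 (the plane).**

*(a) Suppose $\Phi_\lambda\cap\mathbb T^2$ is infinite, as it is for $\lambda$ in the interior of a band. Then $\Phi_\lambda$ is irreducible, and $\lambda$ is not an eigenvalue of $-\Delta+q+v$ for any bounded compactly supported $v$.*

*(b) If $\Phi_\lambda\cap\mathbb T^2$ is finite and $q$ is smooth, some real $v\in C_c^\infty(\mathbb R^2)$ binds $\lambda$.*

*(c) For $q=t(\cos2\pi x_1+\cos 2\pi x_2)$ and a suitable $t$, case (b) occurs at an interior point of the spectrum.*

The necessity proofs follow the division argument of [12, 13]. The existence proofs start from the recipe of [18, 21], and I do not claim as new the existence half of Theorem 1(b) for unrestricted defects. To my knowledge, the full criterion and Theorems 2–4 are new.

Theorems 1–3 replace the particular constructions of [19] by criteria for general operators, and answer the question about evanescent components on graphs. Theorem 4(a) verifies Condition 11 of [12] for every real bounded periodic potential in dimension two. I do not treat on-site potentials for non-real $A$, or $\mathbb R^d$ with $d\ge3$.

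## 2. Two algebraic lemmas

We use two standard facts [2]. The dimension of a real algebraic subset of $\mathbb T^d$ equals the complex dimension of its Zariski closure in $(\mathbb C^*)^d$. Also, if $h,P$ are real-analytic functions and $h$ vanishes wherever $P$ does, then on each compact set $|h|^s\le C|P|$ for some $s,C$ (Łojasiewicz's inequality).

**Lemma 5.** *Let $\kappa=a/b$ with $a,b\in\mathcal R$ coprime, and let $p$ be an irreducible factor of $b$.*

*(i) If $\kappa\in L^2(\mathbb T^d)$, then $p$ is atoral.*

*(ii) If $\kappa$ extends to a $C^\infty$ function on $\mathbb T^d$, then $p$ is evanescent.*

*(iii) If $\kappa$ has an absolutely convergent Fourier series supported in a slab $|\omega\cdot n|\le C$, where $\omega\in\mathbb R^d\setminus\{0\}$, then $p$ is a cylinder.*

*Proof.* The set $Y=Z(p)\cap Z(a)$ has complex dimension at most $d-2$.

(i) Otherwise $Z(p)\cap\mathbb T^d$ contains a smooth $(d-1)$-manifold $M$, which cannot lie in $Y$. Near a point of $M\setminus Y$ we have $|\kappa|\ge c/\operatorname{dist}(\cdot,M)$, so $\kappa\notin L^2$.

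(ii) Suppose $p(z_0)=0$ with $z_0\in\mathbb T^d$. Taking Taylor series in $a=b\kappa$ shows that $b$ divides $a$ in the completed local ring of $\mathcal R$ at $z_0$. Completion is faithfully flat, so $b$ divides $a$ in the local ring itself. Thus $p\mid sa$ for some $s\in\mathcal R$ with $s(z_0)\ne0$. But $p$ divides neither $s$ nor $a$.

(iii) Regard all functions as functions of $k$, where $z=e^{ik}$. The Fourier series of $\kappa$ converges absolutely at $k+t\omega$ for $k\in\mathbb R^d$ and $t\in\mathbb C$. The identity $b\kappa=a$ holds coefficientwise, so
$$p(k+t\omega)=0\ \Longrightarrow\ a(k+t\omega)=0\qquad(k\in\mathbb R^d,\ t\in\mathbb C).\tag{1}$$
Write
$$p(k+t\omega)=\sum_\mu c_\mu(k)e^{i\mu t},\qquad c_\mu(k)=\sum_{\omega\cdot n=\mu}p_ne^{in\cdot k}.$$
If $p$ is not a cylinder, at least two of the $c_\mu(k_0)$ are nonzero for some real $k_0$. By Hadamard's factorization theorem, $t\mapsto p(k_0+t\omega)$ then has a zero $t_0$.

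For small $y\in\omega^\perp\otimes\mathbb C$, let $t_1(y),\dots,t_m(y)$ be the zeros of $t\mapsto p(k_0+y+t\omega)$ near $t_0$, with multiplicity. By Weierstrass preparation,
$$\prod_l a(k_0+y+t_l(y)\omega)$$
is holomorphic in $y$. By (1) it vanishes for real $y$, hence identically. So a local piece of $Y$ projects onto an open subset of $\mathbb C^{d-1}$, contradicting $\dim Y\le d-2$. ∎

Put $D=\det(A(z)-\lambda)\not\equiv0$. For $p\in\mathcal R$, put $p^*(z)=\overline{p(1/\bar z)}$ and $\bar p(z)=\overline{p(\bar z)}$.

**Lemma 6.** *Let $P$ be the product, with multiplicities, of the atoral irreducible factors of $D$. For every $N$ there is $Q=Q^*\in\mathcal R$ such that*
$$K(z)=Q(z)(A(z)-\lambda)^{-1}$$
*is $C^N$ on $\mathbb T^d$, and every irreducible factor of $P$ divides the reduced denominator of some entry of $K$. If $A$ is real, $Q$ can be chosen with real coefficients.*

*The same holds with "evanescent" in place of "atoral", and then $K$ can be chosen holomorphic near $\mathbb T^d$.*

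*Proof.* By dimension, the ideal of Laurent polynomials vanishing on $X=Z(P)\cap\mathbb T^d$ lies in none of the prime ideals $(p)$ with $p\mid P$. By prime avoidance it contains some $h$ coprime to $P$. In the evanescent case take $h=1$.

We have $|h|^s\le C|P|$ on $\mathbb T^d$. Off $X$, the derivatives of $h^M/P$ of order $j$ are therefore $O(|h|^{M-j-s(j+1)})$. So $h^M/P$, extended by zero on $X$, is $C^N$ for large $M$. (Multipliers of this kind are used in [14].) Put $Q_0=h^MD/P$. Then $Q_0$ is coprime to $P$, and
$$Q_0(A(z)-\lambda)^{-1}=(h^M/P)\operatorname{adj}(A(z)-\lambda)$$
has the required regularity.

Since $D^*=D$, the involution $*$ permutes the prime factors of $P$ up to units. If $A$ is real, so does $p\mapsto\bar p$. Take $Q=Q_0Q_0^*$ in general, and $Q=Q_0Q_0^*\bar Q_0\bar Q_0^*$ if $A$ is real. Then $Q$ is still coprime to $P$. Hence $\det K=Q^\nu/D$ has a pole along each factor of $P$, and so does some entry of $K$. ∎

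## 3. Proof of Theorem 1

**Necessity.** If $(A+V)u=\lambda u$, then $f=(A-\lambda)u$ has finite support. So the entries of $\hat u=(A(z)-\lambda)^{-1}\hat f$ are rational, with reduced denominators dividing $D$. If $u$ has unbounded support, some denominator is not a unit, and Lemma 5(i) gives an atoral factor of $D$.

If $u$ decays faster than every power, Lemma 5(ii) shows that all factors of these denominators are evanescent. Then $\hat u$ is holomorphic near $\mathbb T^d$, and $u$ decays exponentially.

**Sufficiency.** Let $\hat u$ be a non-polynomial column of the matrix $K$ from Lemma 6. Then $u\in\ell^2$ has unbounded support and the required decay, and $f=(A-\lambda)u$ has finite support. Let $S=\operatorname{supp}u$.

First set to zero the weights of all edges at the vertices of $\operatorname{supp}f\setminus S$. Since $u$ vanishes at those vertices, the resulting self-adjoint operator $A'$ satisfies $(A'-\lambda)u=f1_S$.

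For each connected component $C$ of the graph induced on $S$,
$$\sum_{x\in C}\overline{u(x)}f(x)=\langle u1_C,(A-\lambda)(u1_C)\rangle\in\mathbb R.$$
Thus the finitely supported function $g=\operatorname{Im}(\bar uf)$ has sum zero on each component. Routing it along finitely many paths gives a real, antisymmetric, finitely supported function $J$ on the edges within $S$, with $\sum_yJ(x,y)=g(x)$. For $x,y\in S$ define
$$V'(x,y)=\frac{-iJ(x,y)}{\overline{u(x)}\,u(y)}\quad(x\ne y),\qquad V'(x,x)=-\operatorname{Re}\frac{f(x)}{u(x)},$$
and let all other entries vanish. Then $V'$ is Hermitian and $\bar u\,V'u=-\bar uf$. Hence $(A'+V'-\lambda)u=0$. ∎

## 4. Proof of Theorem 2

We need a real $u$ that does not vanish on the support of $(A-\lambda)u$. Adding translates of a solution enlarges both supports. We show that large Euclidean balls of translates achieve the required inclusion.

Take $Q$ and $K$ from the appropriate version of Lemma 6, with $N>d$. The Fourier coefficients of $K$ are real and summable. Since $K$ is Hermitian on $\mathbb T^d$, they satisfy $K_{ji}(-n)=K_{ij}(n)$.

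Write $B_L=\{n\in\mathbb Z^d:|n|\le L\}$ for the Euclidean ball, and choose $\rho$ so that the exponents of $Q$ lie in $B_\rho$. Choose an entry $K_{ij}$ whose reduced denominator contains the given non-cylindrical factor. By Lemma 5(iii), the set
$$T=\{n:K_{ij}(n)\ne0\}$$
lies in no slab.

**Step 1: covering.** Exhaust $T$ by finite sets. Their widths in the direction $\omega$ are continuous on the unit sphere and increase pointwise to infinity. By compactness they do so uniformly. By John's ellipsoid theorem, a convex body of minimal width $w$ contains a ball of radius $w/(2d)$. So there are $c\in\mathbb Z^d$ and a finite set $S\subset T-c$ whose convex hull contains the real ball of radius $\rho+1$ about $0$.

We claim that for large $L$,
$$B_{L+\rho}\subset B_L+S\qquad\text{and}\qquad B_{L+\rho}\subset B_L-S.\tag{2}$$
Let $M=\max_{s\in S}|s|$. Given $n\in B_{L+\rho}$, choose $s\in S$ with $s\cdot n\ge(\rho+1)|n|$. For $L$ large, independently of $n$,
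$$|n-s|^2\le(|n|-\rho-1)^2+M^2\le(L-1)^2+M^2\le L^2.$$
This proves the first inclusion. The second follows by reflection.

**Step 2: a generic source.** Put
$$\Sigma_L=(B_L\times\{j\})\cup((c+B_L)\times\{i\}).$$
For real $g$ supported in $\Sigma_L$, define $\hat u=K\hat g$. Then $f=(A-\lambda)u$ has transform $Q\hat g$, so $f$ is supported in $\Sigma_{L+\rho}$.

For each $x\in\Sigma_{L+\rho}$, the linear functional $g\mapsto u(x)$ is nonzero. Indeed, by (2):

- If $x=(c+n,i)$ with $n\in B_{L+\rho}$, write $n=m+s$ with $m\in B_L$ and $s\in S$. The coefficient of $g(m,j)$ is $K_{ij}(c+s)\ne0$.
- If $x=(n,j)$ with $n\in B_{L+\rho}$, write $n=m-s$. The coefficient of $g(c+m,i)$ is $K_{ji}(-c-s)=K_{ij}(c+s)\ne0$.

The $g$ for which $u$ has finite support also form a proper subspace, since $\delta_{(0,j)}$ is not among them. Choose $g$ outside these finitely many proper subspaces. Put $V=-f/u$ on $\Sigma_{L+\rho}$ and $V=0$ elsewhere. This real potential binds $\lambda$, and $u$ inherits the decay of $K$.

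**The counterexample.** Take $\nu=1$, $\lambda=0$, and
$$A(z)=b(z_1)\,(z_1+z_1^{-1}+z_2+z_2^{-1}),\qquad b(z_1)=3+z_1+z_1^{-1}.$$
The symbol changes sign on $\mathbb T^2$, so $0$ is inside the band. The two factors of $b$ are evanescent. The remaining factors, $z_1+z_2$ and $1+(z_1z_2)^{-1}$, each vanish on a circle in $\mathbb T^2$.

Let $V$ be a potential and let $(A+V)u=0$ with $u\in\ell^2$. By Lemma 5(i), $b\hat u\in\mathcal R$. So $u$ is supported in finitely many rows $n_2=\text{const}$. If $u\ne0$, let $u_{\rm top}$ be its highest nonzero row. On the row above it $Vu=0$, and the equation reads $b(z_1)\hat u_{\rm top}(z_1)=0$. This forces $u_{\rm top}=0$, a contradiction. ∎

## 5. Proof of Theorem 3

For a real integrable $w$ on an interval, let
$$\mathbf T(w)\in\mathcal G=SL_2(\mathbb R)^r$$
be the tuple of transfer matrices of $-y''+wy=\lambda_jy$, acting on $(y,y')^{t}$. The map $\mathbf T$ is $C^1$ on $L^1$. The next proof uses standard ideas of geometric control theory [8].

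**Lemma 7.** *For real $q\in L^\infty(0,\ell)$, the map $v\mapsto\mathbf T(q+v)$ from real $C_c^\infty(0,\ell)$ to $\mathcal G$ is onto.*

*Proof.* We show that, on any interval, the image is dense and has nonempty interior. Applying this to the two halves of $(0,\ell)$ proves the lemma, because the product of a dense set and a nonempty open set is all of $\mathcal G$.

*Density.* Let $\mathcal S\subset\mathcal G$ be the set of limits of tuples $\mathbf T(w_n)$ on intervals whose lengths tend to $0$. It is a closed semigroup. Identify a matrix with the corresponding constant tuple, and put
$$L(s)=\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad U(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix}.$$
The potential $s/\varepsilon$ on an interval of length $\varepsilon$ shows that $L(s)\in\mathcal S$ for all real $s$. The zero potential on that interval gives
$$P_\varepsilon=\begin{pmatrix}1+O(\varepsilon^2)&\varepsilon+O(\varepsilon^3)\\-\lambda_j\varepsilon+O(\varepsilon^3)&1+O(\varepsilon^2)\end{pmatrix}_{j=1,\dots,r}.$$
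Any limit as $\varepsilon\to0$ of products $g_\varepsilon P_\varepsilon g'_\varepsilon$, with $g_\varepsilon,g_\varepsilon'\in\mathcal S$, lies in $\mathcal S$. For $t>0$,
$$L\big((t^{-1}-1)/\varepsilon\big)\,P_\varepsilon\,L\big((t-1)/\varepsilon\big)\longrightarrow\operatorname{diag}(t,t^{-1}).$$
Conjugating $P_\varepsilon$ by these diagonal matrices, with $t^2=s/\varepsilon$ or $t^2=\varepsilon/s$, gives
$$U(s)\in\mathcal S,\qquad N_s:=(L(-s\lambda_j))_j\in\mathcal S\qquad(s>0).$$

The element $J=U(1)L(-1)U(1)\in\mathcal S$ has order four. For small $s>0$, each factor of $JN_s$ has trace $-s\lambda_j\in(-2,2)$. So $JN_s$ generates a relatively compact group, and its inverse is a limit of its positive powers. Hence $N_s^{-1}=(JN_s)^{-1}J\in\mathcal S$.

The closed subgroup $\mathcal S\cap\mathcal S^{-1}$ thus contains $J$, all $L(s)$, and all $N_s$. Its Lie algebra contains $(X,\dots,X)$ for every $X\in\mathfrak{sl}_2$, and $(\lambda_jX)_j$ for one nonzero $X$. Since $\mathfrak{sl}_2$ is simple, taking brackets gives $(\lambda_j^mX)_j$ for all $X$ and all $m\ge0$. These span $\mathfrak{sl}_2^{\,r}$ by the Vandermonde determinant. As $\mathcal G$ is connected, $\mathcal S=\mathcal G$.

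Extending short potentials by zero shows that $\mathbf T(L^1)$ is dense on any fixed interval. Finally, $q+C_c^\infty$ is dense in $L^1$.

*Interior.* Let $w$ be a step function with one jump and with both values above $\max_j\lambda_j$. Let $y_j=(c_j,s_j)$ be the standard fundamental system at $\lambda_j$. Variation of constants gives
$$\mathbf T^{-1}\delta\mathbf T=\left(\int\delta w\begin{pmatrix}-c_js_j&-s_j^2\\c_j^2&c_js_j\end{pmatrix}dx\right)_j.$$
If this derivative is not onto, there are symmetric bilinear forms $B_j$, not all zero, such that the functions $\phi_j=B_j(y_j,y_j)$ sum to zero.

On each step, $\phi_j$ is a combination of $1$ and $e^{\pm2\sqrt{w-\lambda_j}\,x}$. The nonzero exponents are distinct, so each $\phi_j$ is constant. Therefore
$$0=\tfrac12\phi_j''=B_j(y_j',y_j')+(w-\lambda_j)\phi_j.$$
The first term on the right is continuous and $w$ jumps, so $\phi_j=0$. This gives $B_j=0$ for all $j$, a contradiction.

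So the derivative is onto at $w$, and hence at some nearby $q+v$. It remains onto when restricted to the dense subspace $C_c^\infty$. The submersion theorem finishes the proof. ∎

**Reduction to vertices.** Periodically insert vertices of degree two with $\alpha_x=0$, so that there are no loops or multiple edges and every $\lambda_j$ lies below the Dirichlet spectrum of every edge.

Fix $\lambda=\lambda_j$. A continuous function solving the equation on each edge is determined by its vertex values, with uniformly equivalent norms on each edge. The expression
$$(Mu)(x)=\sum_eu_e'(x)-\alpha_xu(x)$$
defines a real, symmetric, periodic, finite-range operator, and $\Phi_\lambda=\{\det M(z)=0\}$.

The vertex values of an eigenfunction of the perturbed operator satisfy $Mu=0$ off a finite set. So necessity follows from Lemma 5, as in Section 3.

Conversely, Lemma 6 applied to $M$ gives a real edgewise solution $u\in L^2(\Gamma)$ with unbounded support, the required decay, and $Mu$ finitely supported. If $d=1$ there are no cylinders, and we take $u$ from Theorem 2 instead. In that case $Mu=0$ at every vertex where $u=0$.

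**Repairing the support.** Call a vertex *loose* for an edge set $\mathcal E$ if it has degree at least two in $\Gamma$ and exactly one incident edge in $\mathcal E$. Let $\mathcal E_0$ be the set of edges on which $u\not\equiv0$. At a loose vertex of $\mathcal E_0$ we have $u=0$ and $Mu\ne0$. So there are finitely many such vertices, and none if $d=1$.

If $d\ge2$, every edge $e$ lies in a finite edge set $\mathcal F_e$ without loose vertices. If $e$ lies on a cycle, take that cycle. Otherwise removing $e$ leaves two components.

- A finite component contains a cycle or a vertex of degree one in $\Gamma$.
- An infinite component contains a cycle. Indeed, $\mathbb Z^d$ cannot act freely on a tree, so $\Gamma$ has a cycle, and every vertex is within bounded distance of a translate of it.

On each side, join $e$ by a shortest path to such a cycle or vertex. Let $\mathcal F_e$ consist of $e$, these paths and these cycles.

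At each loose vertex of $\mathcal E_0$, choose an incident edge $e\notin\mathcal E_0$ and add $\mathcal F_e$. The resulting set $\mathcal E\supset\mathcal E_0$ has no loose vertices, and $\mathcal E\setminus\mathcal E_0$ is finite.

**Constructing the potential.** At the finitely many vertices $x$ where $Mu\ne0$ or which meet $\mathcal E\setminus\mathcal E_0$, replace the Cauchy data of $u$ as follows.

- If all incident edges lie in $\mathcal E$, take the value $1$ and real derivatives with sum $\alpha_x$.
- Otherwise take the value $0$ and real derivatives with sum $0$, nonzero exactly on the edges of $\mathcal E$. This is possible because $x$ is not loose.

All vertex conditions now hold. On every edge, the Cauchy data are zero at both ends or nonzero at both ends. So some matrix in $SL_2(\mathbb R)$ maps the data at one end to the data at the other. On all but finitely many edges, the original transfer matrix does this.

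Do this for each $\lambda_j$. On each of the finitely many edges affected for some $j$, Lemma 7 realizes the $r$ required matrices by one smooth potential. The resulting eigenfunctions agree with the original functions $u$ outside a compact set. ∎

## 6. Proof of Theorem 4

Let $\Lambda$ be the period lattice and $\Lambda^*\subset\mathbb R^2=\mathbb C$ its dual. Put $w=q-\lambda$ and
$$H_t(k)=(-i\nabla+k)^2+tw\quad\text{on }L^2(\mathbb R^2/\Lambda),\qquad k\in\mathbb C^2,\ 0\le t\le1.$$
Write $H=H_1$. We use the following standard facts of analytic Fredholm theory (see [10]). The regularized determinant $\mathcal D_t(k)=\det_3\big(H_t(k)(1-\Delta)^{-1}\big)$ is entire in $(k,t)$. It vanishes exactly where $H_t(k)$ is not invertible, and $\mathcal D_1(k)H(k)^{-1}$ is entire.

Thus $\Phi_\lambda=\{\mathcal D_1=0\}/\Lambda^*$, and $\mathbb T^2$ corresponds to real $k$. Since $H(k)^*=H(\bar k)$, the involution $\sigma:k\mapsto\bar k$ preserves $\Phi_\lambda$.

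Put $\xi=k_1+ik_2$ and $\eta=k_1-ik_2$. Then $\sigma(\xi,\eta)=(\bar\eta,\bar\xi)$, and the eigenvalues of the diagonal operator $H_0(k)$ are $(\xi+\gamma)(\eta+\bar\gamma)$ for $\gamma\in\Lambda^*$. Put
$$\tau=|\xi-\bar\eta|=2|\operatorname{Im}k|,\qquad \varrho(\zeta)=\operatorname{dist}(\zeta,\Lambda^*).$$
Fix $\delta>0$ with $|\gamma|>4\delta$ for all nonzero $\gamma\in\Lambda^*$, and let $R=2(\|w\|_\infty+1)/\delta$. One of $|\xi+\gamma|$ and $|\eta+\bar\gamma|$ is at least $\tau/2$. So a Neumann series gives
$$\varrho(\xi)\ge\delta,\quad\varrho(\bar\eta)\ge\delta,\quad\tau\ge R\quad\Longrightarrow\quad\|H_t(k)^{-1}\|\le1.\tag{3}$$

The two-ended structure in the next lemma belongs to the known asymptotic theory of Fermi curves [9, 3, 17]. We give a direct proof for bounded $q$.

**Lemma 8.** *There is an irreducible curve $C$ with $\Phi_\lambda=C\cup\sigma C$.*

*Proof.* The set $\Omega=\{\eta:|\eta|>R+\delta,\ \varrho(\bar\eta)>\delta\}$ is connected, because the small discs removed are pairwise disjoint. Fix $\eta\in\Omega$. By (3), $\mathcal D_t(\cdot,\eta)$ has no zero on $|\xi|=\delta$. For $t=0$ it has exactly one zero inside this circle, counted with multiplicity. By the argument principle, the same holds for $t=1$.

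These zeros form a connected holomorphic graph over $\Omega$, consisting of smooth points of $\{\mathcal D_1=0\}$. Its image in $\Phi_\lambda$ lies in one irreducible component $C$ and meets no other.

Let $C'$ be any component. It is noncompact, so its lift to $\mathbb C^2$ contains a point with $\tau>R+8\delta$. Suppose that both $\varrho(\xi)$ and $\varrho(\bar\eta)$ are at most $\delta$ there. Then the point lies in a closed bidisc of radius $\delta$ centred in $\Lambda^*\times\overline{\Lambda^*}$. The connected component of the lift through this point is noncompact. So it contains a point outside that bidisc and inside the concentric bidisc of radius $2\delta$.

In either case, the lift has a point with $\tau>R+2\delta$ at which $\varrho(\bar\eta)>\delta$ or $\varrho(\xi)>\delta$. If $\varrho(\bar\eta)>\delta$, then (3) forces $\varrho(\xi)<\delta$. After a lattice translation, $|\xi|<\delta$ and $\eta\in\Omega$, so $C'=C$. If $\varrho(\xi)>\delta$, the same argument gives $\sigma C'=C$. ∎

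### Proof of (a)

Real points are fixed by $\sigma$, so they all lie in $C\cap\sigma C$. If $C\ne\sigma C$, this intersection is discrete, and $\Phi_\lambda\cap\mathbb T^2$ is finite. Hence $\Phi_\lambda$ is irreducible. Its real part is an infinite compact real-analytic set, so it contains an analytic arc.

Suppose $u\in L^2$ and $f=(-\Delta+w)u$ is a compactly supported $L^2$ function. Use the Floquet transform
$$\hat u(k,x)=\sum_{n\in\Lambda}u(x+n)e^{-ik\cdot(x+n)}.$$
For bounded $\phi$ supported in a fixed period cell, and almost every real $k$,
$$m(k):=\sum_{n\in\Lambda}e^{-ik\cdot n}\int u(x+n)\phi(x)\,dx=\int e^{ik\cdot x}\big(H(k)^{-1}\hat f(k)\big)(x)\,\phi(x)\,dx.$$
So $m$ is square integrable on the real torus and extends to a periodic meromorphic function, holomorphic off $\Phi_\lambda$.

If $m$ had a pole, its polar curve would be all of $\Phi_\lambda$, by irreducibility. Points of indeterminacy are isolated. Near some point of the real arc, $1/m$ would therefore be holomorphic and vanish on the arc. This contradicts $m\in L^2$. So $m$ is entire.

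On the set described in (3),
$$|m(k)|\le C_\phi e^{c|\operatorname{Im}k|},\tag{4}$$
with $c$ independent of $\phi$. At any other point with $\tau\ge R+4\delta$, apply the maximum principle on the relevant $\delta$-disc in one or both variables. This extends (4) with a larger $C_\phi$. For bounded $\tau$, use periodicity and compactness.

Thus (4) holds everywhere. Shifting contours shows that the Fourier coefficients of $m$ vanish for $|n|>c$. Since $\phi$ is arbitrary, $u$ has compact support. If $u$ solves $(-\Delta+w+v)u=0$, unique continuation gives $u=0$. ∎

### Proof of (b)

*An exterior solution.* Choose a non-real $k^0\in\Phi_\lambda$. Choose a $\Lambda^*$-periodic trigonometric polynomial $h$ that vanishes at the finitely many real points of $\Phi_\lambda$ but not at $k^0$.

The range of $H(k^0)$ is a proper closed subspace, and the vectors $\hat g(k^0)$ with $g\in C_c^\infty$ are dense. Choose $g$ with $\hat g(k^0)$ outside that range. By Łojasiewicz's inequality,
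$$\hat u(k)=h(k)^MH(k)^{-1}\hat g(k)$$
is bounded on a real period cell when $M$ is large. It defines $u\in L^2(\mathbb R^2)$ such that $f=(-\Delta+w)u$ is a finite combination of translates of $g$. In particular $u$ is smooth.

If $u$ had compact support, the identity $H\hat u=h^M\hat g$ would extend to $k^0$, contrary to the choice of $g$. Passing to a real or imaginary part, we may assume that $u$ is real and has unbounded support.

*Removing singular zeros.* Outside a disc containing $\operatorname{supp}f$, the points where $u=0$ and $\nabla u=0$ are isolated [7]. Choose a larger open disc $B$ whose boundary avoids them. Let $\chi$ be smooth, positive on $B$ and zero elsewhere. By Sard's theorem, choose $s$ so that $-s$ is a regular value of $u/\chi$ on $B$.

Then $u_1=u+s\chi$ satisfies $u_1^2+|\nabla u_1|^2>0$ near $\bar B$, and $f_1=(-\Delta+w)u_1$ is supported in $\bar B$.

*Making the source vanish on the nodal set.* Define
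$$\psi=\frac{u_1f_1}{2(u_1^2+|\nabla u_1|^2)}$$
near $\bar B$, and $\psi=0$ elsewhere. For $u_2=e^\psi u_1$ we have
$$f_2:=(-\Delta+w)u_2=e^\psi\big[f_1-2\nabla\psi\cdot\nabla u_1-(\Delta\psi+|\nabla\psi|^2)u_1\big].$$
Where $u_1=0$ we have $2\nabla\psi\cdot\nabla u_1=f_1$, so $f_2=0$ there. The zeros of $u_2$ near $\bar B$ are regular. Hence $v=-f_2/u_2$ extends to a smooth real function supported in $\bar B$. Finally $(-\Delta+q+v)u_2=\lambda u_2$, and $u_2=u$ outside $B$. ∎

### Proof of (c)

Let $[a_m,b_m]$ be the bands of $-d^2/dx^2+t\cos2\pi x$. At $t=0$ we have $a_2-b_1=0<b_1-a_1$. As $t\to\infty$, the standard Mathieu asymptotics give $b_1-a_1=o(\sqrt t)$ and $a_2-b_1\asymp\sqrt t$. By continuity, $a_2-b_1=b_1-a_1$ for some $t$.

For this $t$ put $\lambda=2b_1=a_1+a_2$. The spectrum of the separable two-dimensional operator contains $[2a_1,\lambda]\cup[\lambda,b_1+b_2]$, so $\lambda$ is an interior point of it.

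The only ways to write $\lambda$ as a sum of two points of the one-dimensional spectrum are $b_1+b_1$, $a_1+a_2$ and $a_2+a_1$. So the real Fermi set consists of the three quasimomenta $(\pi,\pi)$, $(0,\pi)$ and $(\pi,0)$. ∎

**Remark.** Part (c) shows that "interior of a band" in [12] cannot be replaced by "interior of the spectrum", even for separable $q$. Also, Filonov and Kachkovskiy [5] proved that two-dimensional band functions attain their global extrema at finitely many points. By part (b), for smooth $q$ every edge of a spectral gap is therefore an eigenvalue for some real $v\in C_c^\infty$. This is contrary to the expectation expressed in [12, §5, item 1].
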